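\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Int}{int}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\CP{\mathbb{CP}}
\def\bB{\mathbb{B}}
\def\cC{\mathcal{C}}
\def\vp{\varphi}
\def\w{\omega}
\def\e{\epsilon}

\begin{document}
\title{Amplifying Lagrangian widths via products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A monotone Lagrangian has width at most twice its displacement energy, while a Lagrangian with an exact cap has infinite width. We show that once products are allowed, nothing lies between these two behaviors. For every closed Lagrangian $Q\subset\C^n$, either all powers $Q^m$ have width at most twice the displacement energy of $Q$, or their widths grow linearly along a subsequence. The proof is a cyclic version of symplectic folding, and it needs no hypothesis on $Q$. It follows that any sublinear width bound for a class of Lagrangians that contains the circles and is closed under products implies the sharp Barraud--Cornea inequality between width and Hofer distance. Starting from the bound of Borman and McLean, we obtain this inequality for all orientable Lagrangians of non-positive curvature, displaceable or not, in Liouville manifolds and in $\CP^n$. We also show that every closed Lagrangian in a Liouville manifold is a factor of one of infinite width, and we compute all relative packing numbers of product tori.
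\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{The width of a Lagrangian}

Let $Q\subset(M^{2n},\w)$ be a closed Lagrangian and write $\bB^{2n}_R=\{z\in\C^n:\pi\abs{z}^2\le R\}$. Following Barraud--Cornea \cite{BC06,BC07}, call a symplectic embedding $\iota:\bB^{2n}_R\to M$ \textbf{relative} to $Q$ if the preimage of $Q$ is the real disk $\bB^{2n}_R\cap\R^n$. The \textbf{width} $w(Q)$ is the supremum of the capacities $R$ of such balls. If $Q'$ is a second Lagrangian, $w(Q,Q')$ is the same supremum taken over the balls that miss $Q'$.

Two inequalities are expected of a rigid Lagrangian. The first compares the width with the displacement energy:
\begin{equation}\label{e:I}
w(Q)\le 2\,e(Q).
\end{equation}
The second is predicted by a conjecture of Barraud--Cornea \cite[Conjecture 3.15]{BC06}. It says that for every $Q'$ Hamiltonian isotopic to $Q$,
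\begin{equation}\label{e:II}
w(Q,Q')\le 2\,d(Q,Q'),
\end{equation}
where $d$ is the Hofer distance. Both hold for monotone Lagrangians. Both fail for the Lagrangians with exact caps built in \cite{EEMS13}, which have infinite width by a theorem of Dimitroglou Rizell \cite{Di15}. For Lagrangians that need not be monotone, Borman and McLean proved the following.

\begin{thm}[{\cite[Theorem 1.1]{BM14}}]\label{t:BM}
Let $Q$ be a closed, oriented, displaceable Lagrangian in a Liouville manifold. If $Q$ carries a metric of non-positive sectional curvature, then $w(Q)\le 4\,e(Q)$.
\end{thm}

This leaves open what can happen between \eqref{e:I} and infinite width. For instance, a natural class of Lagrangians might obey a bound $w\le C\,e$ whose best constant $C$ is larger than $2$.

\subsubsection{An overview of our method}

We do not look for further holomorphic curves. Instead we suppose that \eqref{e:I} fails, by however small a margin, and use the failure to construct much larger balls. A relative ball of capacity greater than $2e(Q)$ has enough room in it to carry out a displacement of a \emph{second} copy of $Q$. While the second copy is displaced, the first one no longer obstructs anything in $Q\times Q$. We arrange $m$ copies in a cycle, each one displacing the next, and obtain a relative ball whose capacity is proportional to $m$.

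\subsubsection{A dichotomy for Lagrangian widths}

Write $Q^m$ for the $m$-fold product of $Q$. Its displacement energy is at most $e(Q)$.

\begin{thm}\label{t:main}
Let $Q\subset\C^n$ be any closed Lagrangian. If $R$ is a real number with $2e(Q)<R\le w(Q)$, then for every $m$
\begin{equation}\label{e:main}
w(Q^m)\ \ge\ \Big\lfloor\frac m2\Big\rfloor\,\frac{(R-2e(Q))^2}{13\,R}.
\end{equation}
Consequently every closed Lagrangian $Q\subset\C^n$ satisfies exactly one of the following:
\begin{enumerate}
\item[(i)] $w(Q^m)\le 2\,e(Q)$ for all $m$;
\item[(ii)] $\limsup_{m\to\infty} w(Q^m)/m>0$.
\end{enumerate}
\end{thm}

Thus the stable width $\sup_m w(Q^m)$ is either at most $2e(Q)$ or infinite. Nothing is assumed about the topology, the orientability or the Maslov class of $Q$. Both alternatives occur, and the threshold is optimal, since circles give equality in (i) for every $m$. In a general Liouville manifold we need one auxiliary factor. Let $C_b\subset\C$ be the round circle enclosing area $b$.

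\begin{thm}\label{t:Liouville}
Let $Q$ be a closed Lagrangian in a Liouville manifold, and suppose $2e(Q)<R\le w(Q)$ with $R$ finite. If $2b\ge R$, then for every $m$
$$
w\big((Q\times C_b)^m\big)\ \ge\ m\,\frac{(R-2e(Q))^2}{13\,R}.
$$
\end{thm}

\subsubsection{Sharp bounds from crude bounds}

Read in the contrapositive, these theorems say that a very weak upper bound on widths already implies the sharp one.

\begin{thm}\label{t:class}
Let $\cC$ be a class of closed Lagrangians in Liouville manifolds that contains the circles $C_b$ and is closed under products. Suppose that $\liminf_{m\to\infty}w(Q^m)/m=0$ for every displaceable $Q\in\cC$. Then every $Q\in\cC$, displaceable or not, satisfies \eqref{e:I} and \eqref{e:II}.
\end{thm}

The hypothesis follows from any bound $w(Q)\le C_n\,e(Q)$ with $C_n=o(n)$, where $n=\dim Q$. In particular it follows from Theorem~\ref{t:BM} for the class treated there, and we obtain the Barraud--Cornea inequality for that class.

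\begin{cor}\label{c:BC}
Let $M$ be a Liouville manifold or $\CP^n$, and let $Q\subset M$ be a closed orientable Lagrangian that carries a metric of non-positive sectional curvature. Then
$$
w(Q,Q')\le 2\,d(Q,Q')
$$
for every $Q'$ Hamiltonian isotopic to $Q$. Moreover $Q$ satisfies \eqref{e:I}.
\end{cor}

This applies to all Lagrangian tori in these manifolds. By Lemma~\ref{l:circle} the constant $2$ cannot be lowered.

\subsubsection{Infinite width and relative packings}

For compact sets $K,X\subset M$ let $e(K,X)$ be the infimum of the Hofer energy needed to move $K$ off $X$. Define the \textbf{escape energy} of $X$ by
$$
E(X)=\sup\{e(K,X): K\subset M\mbox{ compact}\}.
$$
It is finite for every compact $X\subset\C^n$. A single step of our construction shows that a sufficiently wide factor of a product behaves like $\R^n\subset\C^n$.

\begin{thm}\label{t:absorb}
Let $Q_1\subset M_1^{2n}$ and $Q_2\subset M_2$ be closed Lagrangians, where $M_1$ is a Liouville manifold. Let $K\subset M_2$ be a compact set with $2\,e(K,Q_2)<w(Q_1)$. Then for every $A>0$ there is a symplectic embedding $h:\bB^{2n}_A\times K\to M_1\times M_2$ with
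$$
h^{-1}(Q_1\times Q_2)=(\bB^{2n}_A\cap\R^n)\times(K\cap Q_2).
$$
\end{thm}

One consequence is that infinite width spreads from a small factor to the whole product.

\begin{cor}\label{c:infinite}
Let $\Lambda\subset\C^k$ be a closed Lagrangian of infinite width.
\begin{enumerate}
\item[(i)] If $Q$ is a closed Lagrangian in a Liouville manifold and $w(Q)>2E(\Lambda)$, then $Q\times\Lambda$ has infinite width. In particular, for every such manifold and every closed Lagrangian $Q$ in it, $w(Q\times\lambda\Lambda)=\infty$ for all small $\lambda>0$.
\item[(ii)] Let $\Lambda\cong S^1\times S^2$ be the Lagrangian in $\C^3$ from \cite{EEMS13}, and let $\rho>0$ generate its group of disk areas. Then
$$
w(\Lambda\times C_\rho)=2\rho,\qquad\mbox{while}\qquad w(\Lambda\times C_b)=\infty\ \mbox{ for }b>E(\Lambda).
$$
Hence finiteness of the width is not invariant under Lagrangian isotopy.
\end{enumerate}
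\end{cor}

Let $w_k(Q)$ be the supremum of those $R$ for which there are $k$ pairwise disjoint balls of capacity $R$ relative to $Q$. Borman and McLean ask about upper bounds for $w_k$. For a large family of Lagrangians these numbers do not decay at all.

\begin{cor}\label{c:packing}
If $Q$ is a closed Lagrangian in a Liouville manifold and $b>E(Q)$, then $w_k(Q\times C_b)\ge w(Q)$ for all $k$. Every product torus $T=C_{a_1}\times\dots\times C_{a_n}\subset\C^n$ with $n\ge2$ satisfies
$$
w_k(T)=2\min_i a_i=2\,e(T)\qquad\mbox{for all }k\ge1.
$$
\end{cor}

\subsubsection{Previous width bounds and previous uses of folding}

Inequality \eqref{e:II} was proved by Barraud--Cornea \cite{BC07} when $\w$ vanishes on $\pi_2(M,Q)$, and by Charette for monotone Lagrangians \cite{Ch12} and for orientable surfaces \cite{Ch15}. In the monotone case \eqref{e:I} comes from the uniruling theorems of Albers \cite{Al05} and Biran--Cornea \cite{BC09}. Beyond Theorem~\ref{t:BM}, Faisal--Li \cite{FL26} have recently bounded the widths of aspherical spin Lagrangians using chain level string topology. We therefore claim no priority for the last sentence of Corollary~\ref{c:BC}, which is a step towards \eqref{e:II}. Relative packings of closed manifolds are studied in \cite{BC09,Bu10,Ri14}.

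The idea of displacing a fiber along a thin strip is the symplectic folding of Lalonde--McDuff \cite{LM95}, developed further by Schlenk \cite{Sc05}. Proposition~\ref{p:fold} is a relative version of it. The passage from Hofer distance to a product with a circle follows Polterovich \cite{Po93}, and removing a constant by taking powers is the familiar tensor power trick. As far as we know, the cyclic arrangement of folds in Section~\ref{s:cyclic} and the resulting dichotomy are new.

\subsection{An overview of the proof of the main result}

\subsubsection{A single fold}

Write $z=x+iy$, and extend a relative ball of capacity $R$ to a much larger ball, about whose intersection with $Q$ we know nothing. We use only a thin slab $\{\abs x<\delta\}$ in the large ball. As $\abs y$ increases from $0$ to the edge of the relative ball, we run a Hamiltonian isotopy of a second factor. This shifts $x$ by an amount proportional to the Hamiltonian. The shifted points stay in the relative ball, where $y\ne0$ keeps them off $Q$, provided that the isotopy has energy less than $R/2$. For larger $\abs y$ the slab may meet $Q$, but by then the second factor has been moved off its own Lagrangian.

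\subsubsection{Closing up the cycle}

With $m$ factors we let the $i$-th fold displace the $(i+1)$-st factor, for $i\in\Z/m$. The resulting equations are circular. They can be solved uniquely at any point where one of the folds has not yet started, since the cycle is broken there. This defines a symplectic immersion, and it is injective on each region where a given fold has not started.

\subsubsection{Injectivity}

A fold can only start in a coordinate that is at a definite distance from the origin. In a ball of capacity $cm$, with $c$ small, fewer than half of the coordinates of any point are that far out. Any two points of the ball therefore break the cycle at a common place, and so the immersion is an embedding.

\subsection{Further discussion}

The natural conjecture behind Theorem~\ref{t:main} is that $w(Q)>2e(Q)$ forces $w(Q)=\infty$, with no powers taken. We have not proved this, and we know of no closed Lagrangian in $\C^n$ with $2e(Q)<w(Q)<\infty$. Our construction uses up one factor for each gain in capacity, so it cannot give infinite width in a fixed dimension. By Theorem~\ref{t:main}, the conjecture would follow if finiteness of $w(Q)$ implied $w(Q^m)=o(m)$.

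The conjecture of Barraud--Cornea asserts the existence of holomorphic curves, and \eqref{e:II} is a consequence of it. We prove the inequality and do not produce the curves. Holomorphic curves enter this paper only through Theorem~\ref{t:BM} and through the finite value in Corollary~\ref{c:infinite}(ii).

\section{Energies and relative balls}

\subsection{Conventions}

We use $\w_0=dx\wedge dy$ on $\C^n$ and $\w(X_H,\cdot)=-dH$, so that $\dot x=-\partial_yH$ and $\dot y=\partial_xH$. A symplectic embedding of a compact set is the restriction of a symplectic embedding of a neighborhood. Liouville manifolds are complete and of finite type, as in \cite{BM14}, and a product of Liouville manifolds is again one.

For $H\in C^\infty_c([0,1]\times M)$ let $\vp_H^t$ be its flow and let $\norm H=\max_t(\max H_t-\min H_t)$. Then
$$
e(K,X)=\inf\{\norm H:\vp_H^1(K)\cap X=\emptyset\},\qquad
d(Q,Q')=\inf\{\norm H:\vp^1_H(Q)=Q'\},
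$$
and $e(X)=e(X,X)$. Since $-H_{1-t}$ generates the inverse of $\vp^1_H$, we have $e(K,X)=e(X,K)$.

If the range of $H_t$ contains $0$, then multiplying $H_t$ by a cut-off function with values in $[0,1]$ does not increase its oscillation. We may therefore move compact sets using such Hamiltonians even when they are not compactly supported. Together with the inclusion $\bB_R^{2n_1+2n_2}\subset\bB^{2n_1}_R\times\bB^{2n_2}_R$, this gives
\begin{equation}\label{e:product}
e(Q_1\times Q_2)\le e(Q_1)\qquad\mbox{and}\qquad w(Q_1\times Q_2)\ge\min\{w(Q_1),w(Q_2)\}.
\end{equation}
We also use the standard fact that $e(C_b)\le e(\bB^2_b)=b$.

\subsection{Three elementary embeddings}

\begin{lem}\label{l:circle}
Let $R<2b$ and $\e>0$. There is a disk $K\subset\C$ of capacity $R$, embedded relative to $C_b$, with $e(K,C_b)<R/2+\e$. In particular $w(C_b)\ge2b$.
\end{lem}
\begin{proof}
Use coordinates $I=\pi\abs z^2$ and $\theta\in\R/\Z$, in which $\w_0=dI\wedge d\theta$. Choose $\theta_0<1/2$ and $I_0<b$ with $R<4\theta_0I_0<R+\e$. Let $f$ be an odd function whose derivative is positive and slightly larger than $\sqrt{R/\pi-x^2}/I_0$. Then
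$$
(x,y)\mapsto(\theta,I)=\big(f(x),\,b-y/f'(x)\big)
$$
embeds $\bB^2_R$ in the rectangle $\{\abs\theta\le\theta_0,\ \abs{I-b}\le I_0\}$, relative to $C_b$. Now take a function of $\theta$ whose slope on $[-\theta_0,\theta_0]$ is constant and slightly less than $-I_0$. Its oscillation can be made arbitrarily close to $2\theta_0I_0$, and its time-one map pushes the rectangle into $\{I>b\}$.
\end{proof}

\begin{lem}\label{l:extend}
Let $M$ be a Liouville manifold. For every $S>R$, every symplectic embedding $\iota:\bB^{2n}_R\to M$ extends to a symplectic embedding $j:\bB^{2n}_S\to M$.
\end{lem}
\begin{proof}
This is the usual extension after restriction argument. If $\psi^t$ is the Liouville flow, then $\iota_t(z)=\psi^t(\iota(e^{-t/2}z))$ is a symplectic embedding of $\bB^{2n}_{e^tR}$. The restrictions of the $\iota_t$ to $\bB^{2n}_R$ form a path of symplectic embeddings of a contractible set. So there is a Hamiltonian isotopy $\Psi_t$ of $M$ with $\iota_t=\Psi_t\circ\iota$ on $\bB^{2n}_R$. Take $j=\Psi_t^{-1}\circ\iota_t$ with $e^tR=S$.
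\end{proof}

\begin{lem}\label{l:slab}
For $0<\delta_1<\delta$ there is a symplectic embedding $F:\C^n\to\{\abs x<\delta\}$ that is the identity on $\{\abs x\le\delta_1\}$ and satisfies $F^{-1}(\R^n)=\R^n$.
\end{lem}
\begin{proof}
Let $f$ be a diffeomorphism from $\R^n$ onto the open ball of radius $\delta$ that is the identity near the closed ball of radius $\delta_1$. Take $F(x,y)=(f(x),Df(x)^{-T}y)$.
\end{proof}

\subsection{The escape energy}

Folding will require us to move a Lagrangian off a very large set, and not merely off itself. The next lemma shows that in a product this costs nothing extra.

\begin{lem}\label{l:escape}
\begin{enumerate}
\item[(i)] If $X$ is a compact subset of a Liouville manifold $M$ and $X'\subset\C^k$ is compact, with $k\ge1$, then $E(X\times X')\le e(X)$.
\item[(ii)] If $X\subset\bB^2_a\times\C^{n-1}$ is compact, then $E(X)\le a$.
\end{enumerate}
\end{lem}
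\begin{proof}
Both parts use the invariance of the Hofer norm under conjugation.

For (i), let $\vp=\vp^1_H$ displace $X$. Choose a compactly supported function $u$ on $M$ that equals $0$ near $X$ and $1$ near $\vp(X)$. For $v\in\C^k$ let $\ell$ be the linear function whose time-one map is translation by $v$. Let $g$ be the time-one map of the Hamiltonian $u(p)\ell(z)$ on $M\times\C^k$. It is defined everywhere, because $u$ and $\ell$ are constant along the flow. It fixes $X\times\C^k$ pointwise and acts on $\vp(X)\times\C^k$ as translation by $v$. Hence
$$
g\circ(\vp\times\id)\circ g^{-1}\,(X\times X')=\vp(X)\times(X'+v).
$$
This map is generated by $H_t\circ\mathrm{pr}_M\circ g^{-1}$, which has the same range as $H_t$. For $v$ large the right hand side misses any given compact set.

For (ii), let $\vp$ displace $B=\bB^2_a$ in $\C$ with energy less than $a+\e$. The disk $\vp(B)$ lies in the connected unbounded set $\C\setminus B$. So there is a compactly supported area-preserving diffeomorphism $g$ that fixes $B$ pointwise and carries $\vp(B)$ outside any given compact set. Now use $(g\vp g^{-1})\times\id$.
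\end{proof}

\section{Folding inside a relative ball}\label{s:fold}

Throughout this section we fix numbers $0<2D<R$ and put $r=\sqrt{R/\pi}$. We also fix
\begin{equation}\label{e:delta}
0<\delta<\frac{R-2D}{8r}\qquad\mbox{and set}\qquad\tau=\sqrt{r^2-\delta^2}.
\end{equation}
Since $\delta<\pi r/8<r/\sqrt2$, we have $\delta<\tau$.

\subsection{The cut-off function}

The following lemma is the source of the constant $2$ in all of our results.

\begin{lem}\label{l:beta}
There is a smooth function $\beta:\R^n\to[0,1]$ with $\beta(y)=0$ for $\abs y\le\delta$ and $\beta(y)=1$ for $\abs y\ge\tau$, such that
\begin{equation}\label{e:room}
\Big(\delta+\tfrac D2\abs{\nabla\beta(y)}\Big)^2+\abs y^2<r^2\qquad\mbox{whenever }\abs y<\tau.
\end{equation}
\end{lem}
\begin{proof}
The integral $\int_\delta^\tau(\sqrt{r^2-t^2}-\delta)\,dt$ is the area of a quarter disk of radius $r$ from which two strips of width $\delta$ have been removed. By \eqref{e:delta} it is at least
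$$
\frac{\pi r^2}4-2\delta r=\frac R4-2\delta r>\frac D2.
$$
So there is a smooth function $g\ge0$, compactly supported in $(\delta,\tau)$, with $\int g=D/2$ and $g(t)<\sqrt{r^2-t^2}-\delta$ for $0\le t<\tau$. Set $\beta(y)=\frac2D\int_0^{\abs y}g(t)\,dt$.
\end{proof}

\subsection{The folding map}

\begin{prop}\label{p:fold}
Let $S>R$, and let $j:\bB^{2n}_S\to M$ be a symplectic embedding whose restriction to $\bB^{2n}_R$ is relative to $Q$. Let $N$ be a symplectic manifold and let $H\in C_c^\infty([0,1]\times N)$ satisfy $\norm H<D$. Put
$$
Z=\{z\in\Int\bB^{2n}_S:\abs x<\delta\}.
$$
Then there is a symplectic embedding $\Phi=(\Phi',\Phi''):Z\times N\to M\times N$ such that:
\begin{enumerate}
\item[(a)] $\Phi'(z,p)\in j(\bB^{2n}_S)$ for all $(z,p)$.
\item[(b)] If $\abs y\le\delta$, then $\Phi(z,p)=(j(z),p)$.
\item[(c)] If $\abs y<\tau$, then $\Phi'(z,p)\in Q$ if and only if $y=0$.
\item[(d)] If $\abs y\ge\tau$, then $\Phi''(z,p)=\vp^1_H(p)$.
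\end{enumerate}
\end{prop}
\begin{proof}
After subtracting a smooth function of $t$, which does not change the flow, we may assume $\abs{H_t}\le D/2$. On $\C^n\times N$ consider the Hamiltonian
$$
\widehat H_s(x,y,p)=\beta(y)\,H_{s\beta(y)}(p),\qquad s\in[0,1].
$$
It does not depend on $x$. So along its flow $y$ and $\beta=\beta(y)$ are constant, and $p(s)=\vp_H^{s\beta}(p(0))$. Since $dH_t(X_{H_t})=0$, the remaining equation is
$$
\dot x=-\Big(H_{s\beta}(p(s))+s\beta\,(\partial_tH)_{s\beta}(p(s))\Big)\nabla\beta
=-\frac d{ds}\Big(s\,H_{s\beta}(p(s))\Big)\nabla\beta.
$$
The time-one map is therefore the symplectomorphism
$$
G(x,y,p)=(x',y,p'),\qquad p'=\vp_H^{\beta(y)}(p),\qquad x'=x-H_{\beta(y)}(p')\,\nabla\beta(y).
$$

Let $z=(x,y)\in Z$. If $\abs y\ge\tau$, then $\beta(y)=1$ and $\nabla\beta(y)=0$, so $x'=x$ and $p'=\vp^1_H(p)$. If $\abs y<\tau$, then $\abs{x'}\le\delta+\frac D2\abs{\nabla\beta(y)}$, so $(x',y)$ lies in the interior of $\bB^{2n}_R$ by \eqref{e:room}. In both cases $(x',y)\in\Int\bB^{2n}_S$, and we may define
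$$
\Phi=(j\times\id)\circ G|_{Z\times N}.
$$
This is a symplectic embedding satisfying (a) and (d). Property (b) holds because $\beta$ and $\nabla\beta$ vanish for $\abs y\le\delta$. Property (c) holds because $G$ preserves $y$ and $j$ is relative to $Q$ on $\bB^{2n}_R$.
\end{proof}

One fold is enough for Theorem~\ref{t:absorb}.

\begin{proof}[Proof of Theorem~\ref{t:absorb}]
Choose $D$ and $R$ with $2e(K,Q_2)<2D<R<w(Q_1)$, and choose $\delta$ as in \eqref{e:delta}. Choose $H$ on $N=M_2$ with $\norm H<D$ and $\vp_H^1(K)\cap Q_2=\emptyset$. Let $F$ be as in Lemma~\ref{l:slab}, and take $S>R$ so large that $F(\bB^{2n}_A)\subset Z$. By Lemma~\ref{l:extend}, a ball of capacity $R$ relative to $Q_1$ extends to an embedding $j$ of $\bB^{2n}_S$. Let $\Phi$ be the resulting folding map and put $h=\Phi\circ(F\times\id)$.

Let $(z,p)\in Z\times K$. If $\abs y\ge\tau$, then $\Phi''(z,p)\notin Q_2$ by (d). If $0<\abs y<\tau$, then $\Phi'(z,p)\notin Q_1$ by (c). If $y=0$, then by (b) and (c) the point $\Phi(z,p)$ lies in $Q_1\times Q_2$ exactly when $p\in Q_2$. Since $F^{-1}(\R^n)=\R^n$, the theorem follows.
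\end{proof}

\section{Proving Theorem~\ref{t:main} by cyclic folding}\label{s:cyclic}

Theorems~\ref{t:main} and~\ref{t:Liouville} will be deduced from the following statement about the escape energy.

\begin{thm}\label{t:cyclic}
Let $m\ge2$, and let $Q_i\subset M_i^{2n_i}$, for $i\in\Z/m$, be closed Lagrangians in Liouville manifolds. Suppose $0\le 2D<R<\infty$, and suppose $w(Q_i)\ge R$ and $E(Q_i)\le D$ for all $i$. Then
$$
w\Big(\prod_iQ_i\Big)\ \ge\ \frac{\pi^2}{128}\cdot\frac{m\,(R-2D)^2}{R}\ \ge\ \frac{m\,(R-2D)^2}{13\,R}.
$$
\end{thm}

The bound is continuous in $R$ and $D$. So in the proof we may assume $w(Q_i)>R$ and $E(Q_i)<D$.

\subsection{The data}

We make our choices in the following order.
\begin{enumerate}
\item[(1)] Choose $\delta$ as in \eqref{e:delta}, choose $0<\delta_1<\delta$, and put $A=\frac m2\pi\delta_1^2$.
\item[(2)] Let $F_i:\C^{n_i}\to\{\abs x<\delta\}$ be as in Lemma~\ref{l:slab}. Choose $S>R$ so large that for each $i$ the set $F_i(\bB^{2n_i}_A)$ lies in $Z_i=\{z\in\Int\bB^{2n_i}_S:\abs x<\delta\}$.
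\item[(3)] Using Lemma~\ref{l:extend}, choose symplectic embeddings $j_i:\bB^{2n_i}_S\to M_i$ that are relative to $Q_i$ on $\bB^{2n_i}_R$.
\item[(4)] Using $E(Q_i)<D$, choose Hamiltonians $H_i$ on $M_i$ with $\norm{H_i}<D$ and
\begin{equation}\label{e:away}
\vp^1_{H_i}\big(j_i(\bB^{2n_i}_S)\big)\cap Q_i=\emptyset.
\end{equation}
\item[(5)] Let $\Phi_i:Z_i\times M_{i+1}\to M_i\times M_{i+1}$ be the map of Proposition~\ref{p:fold} for the embedding $j_i$ and the Hamiltonian $H_{i+1}$.
\end{enumerate}

\subsection{The cyclic system}

Given $z=(z_i)\in\prod_iZ_i$, consider the following system of equations for unknown points $a_i,P_i\in M_i$:
\begin{equation}\label{e:system}
(a_i,P_{i+1})=\Phi_i(z_i,a_{i+1})\qquad\mbox{for all }i\in\Z/m.
\end{equation}
For $k\in\Z/m$ define the open set $U_k=\{z\in\prod_iZ_i:\abs{y_k}<\delta\}$, and let $U=\bigcup_kU_k$.

\begin{lem}\label{l:solve}
For $z\in U$ the system \eqref{e:system} has a unique solution. The resulting map
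$$
h:U\to\prod_iM_i,\qquad h(z)=(P_i)_i,
$$
restricts to a symplectic embedding on each $U_k$.
\end{lem}
\begin{proof}
Let $z\in U_k$. By (b), the $k$-th equation is equivalent to
$$
a_k=j_k(z_k)\qquad\mbox{and}\qquad P_{k+1}=a_{k+1}.
$$
In particular it determines $a_k$ without reference to $a_{k+1}$. Equation $k-1$ then determines $a_{k-1}$ and $P_k$, equation $k-2$ determines $a_{k-2}$ and $P_{k-1}$, and so on. After $m-1$ steps, equation $k+1$ determines $a_{k+1}$ and $P_{k+2}$. Finally $P_{k+1}=a_{k+1}$. This proves existence and uniqueness. The system does not involve $k$, so $h$ is well defined on $U$.

The same procedure expresses $h|_{U_k}$ as a composition. First apply $j_k$ in the $k$-th slot. Then, for $i=k-1,k-2,\dots,k-(m-1)$ in this order, apply $\Phi_i$ in the slots $i$ and $i+1$. Each of these maps is a symplectic embedding, hence so is $h|_{U_k}$.
\end{proof}

\begin{lem}\label{l:relative}
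For $z\in U$, we have $h(z)\in\prod_iQ_i$ if and only if $y_i=0$ for all $i$.
\end{lem}
\begin{proof}
If all $y_i$ vanish, then $P_i=a_i$ by (b), and $a_i\in Q_i$ by (c).

Conversely suppose $P_i\in Q_i$ for all $i$. We claim that
\begin{equation}\label{e:induct}
\abs{y_{i-1}}<\delta\quad\Longrightarrow\quad y_i=0.
\end{equation}
Suppose first that $\abs{y_i}\ge\tau$. Then $P_{i+1}=\vp^1_{H_{i+1}}(a_{i+1})$ by (d). The point $a_{i+1}$ lies in the image of $j_{i+1}$ by (a), so $P_{i+1}\notin Q_{i+1}$ by \eqref{e:away}. This is a contradiction, and hence $\abs{y_i}<\tau$. If now $\abs{y_{i-1}}<\delta$, then (b) applied to equation $i-1$ gives $a_i=P_i\in Q_i$. So $y_i=0$ by (c), which proves \eqref{e:induct}.

Since $z\in U_k$ for some $k$, we can apply \eqref{e:induct} successively for $i=k+1,\dots,k+m$. This shows that every $y_i$ vanishes.
\end{proof}

\subsection{Embedding the ball}

\begin{proof}[Proof of Theorem~\ref{t:cyclic}]
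Let $B$ be the ball of capacity $A$ in $\prod_i\C^{n_i}$, and let $F=\prod_iF_i$. By choice (2), $F(B)\subset\prod_iZ_i$.

Call an index $i$ \emph{large} for a point $\zeta=(\zeta_i)\in B$ if $\abs{\zeta_i}>\delta_1$. Since $\sum_i\abs{\zeta_i}^2\le\frac m2\delta_1^2$, each point of $B$ has fewer than $m/2$ large indices. If $k$ is not large for $\zeta$, then $F_k(\zeta_k)=\zeta_k$, and so $F(\zeta)\in U_k$. In particular $F(B)\subset U$, and $h\circ F$ is a symplectic immersion of a neighborhood of $B$.

Let $\zeta,\zeta'\in B$ be distinct. Together they have fewer than $m$ large indices, so some index $k$ is large for neither. Then $F(\zeta)$ and $F(\zeta')$ are distinct points of $U_k$, where $h$ is injective by Lemma~\ref{l:solve}. Thus $h\circ F$ is injective on the compact set $B$, and hence it embeds a neighborhood of $B$. By Lemmas~\ref{l:slab} and~\ref{l:relative} this embedding is relative to $\prod_iQ_i$.

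We conclude that $w(\prod_iQ_i)\ge\frac m2\pi\delta_1^2$. Letting $\delta_1$ tend to $(R-2D)/(8r)$ and using $\pi r^2=R$ gives the first inequality. The second holds because $13\pi^2>128$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
For $m\le3$ the right hand side of \eqref{e:main} is less than $R$, and the bound follows from \eqref{e:product}. For $m\ge4$ write $Q^m$ as a product of $\lfloor m/2\rfloor\ge2$ blocks, each equal to $Q^2$ or $Q^3$. Every block has width at least $R$ by \eqref{e:product}, and escape energy at most $e(Q)$ by Lemma~\ref{l:escape}(i). Now \eqref{e:main} follows from Theorem~\ref{t:cyclic} with $D=e(Q)$.

The two alternatives exclude each other, since $e(Q)$ is finite. If (i) fails, then $w(Q^l)>2e(Q)\ge2e(Q^l)$ for some $l$. Applying \eqref{e:main} to $Q^l$ shows that $w(Q^{lm})$ grows at least linearly in $m$, which gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:Liouville}]
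By Lemma~\ref{l:circle} and \eqref{e:product} we have $w(Q\times C_b)\ge R$, which settles the case $m=1$. By Lemma~\ref{l:escape}(i) we have $E(Q\times C_b)\le e(Q)$. For $m\ge2$ apply Theorem~\ref{t:cyclic} to $m$ copies of $Q\times C_b$.
\end{proof}

\section{The Barraud--Cornea inequality}

We first record the form in which Theorem~\ref{t:absorb} will be used.

\begin{lem}\label{l:many}
In Theorem~\ref{t:absorb}, suppose that $K$ is a ball of capacity $R$ embedded relative to $Q_2$. Then $w_k(Q_1\times Q_2)\ge R$ for every $k$.
\end{lem}
\begin{proof}
For $A$ large, $\bB^{2n}_A$ contains $k$ disjoint translates of $\bB^{2n}_R$ by real vectors. The product of each with $K$ contains a ball of capacity $R$, and $h$ embeds these balls disjointly and relative to $Q_1\times Q_2$.
\end{proof}

\subsection{Liouville manifolds}

\begin{proof}[Proof of Theorem~\ref{t:class}]
Suppose that $Q\in\cC$ violates \eqref{e:I}. By Theorem~\ref{t:Liouville}, for $b$ large the widths of the powers of $Q\times C_b$ grow at least linearly. But $Q\times C_b$ is a displaceable member of $\cC$, which contradicts the hypothesis. So \eqref{e:I} holds throughout $\cC$.

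Now suppose that $Q\in\cC$ violates \eqref{e:II}. Then there is a ball $K$ relative to $Q$ and disjoint from $Q'$, of capacity $R>2d(Q,Q')$. Any isotopy taking $Q$ to $Q'$ moves $Q$ off $K$, so $e(K,Q)\le d(Q,Q')$. Choose $b$ with
$$
d(Q,Q')<b<R/2.
$$
Then $2e(K,Q)<2b\le w(C_b)$, and Lemma~\ref{l:many} applies with $Q_1=C_b$ and $Q_2=Q$. It gives
$$
w(C_b\times Q)\ \ge\ R\ >\ 2b\ \ge\ 2\,e(C_b\times Q).
$$
This contradicts \eqref{e:I} for $C_b\times Q\in\cC$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:BC} for Liouville manifolds]
Let $\cC$ consist of the closed orientable Lagrangians in Liouville manifolds that carry a metric of non-positive sectional curvature. This class contains the circles and is closed under products. If $Q\in\cC$ is displaceable, Theorem~\ref{t:BM} gives $w(Q^m)\le4e(Q^m)\le4e(Q)$ for all $m$. So Theorem~\ref{t:class} applies.
\end{proof}

\subsection{Projective space}

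Normalize $\CP^n$ so that a line has area $1$. It is then the reduction of the sphere $\Sigma=\partial\bB^{2n+2}_1$, and we write $\mathrm{pr}:\Sigma\to\CP^n$ for the Hopf map. Let $\lambda_0=\frac12(x\,dy-y\,dx)$ and $\alpha=\lambda_0|_\Sigma$. A closed Lagrangian $Q\subset\CP^n$ lifts to a closed Lagrangian $\widehat Q=\mathrm{pr}^{-1}(Q)\subset\C^{n+1}$.

\begin{lem}\label{l:lift}
For Hamiltonian isotopic closed Lagrangians $Q,Q'\subset\CP^n$ we have
$$
e(\widehat Q)\le e(Q),\qquad d(\widehat Q,\widehat Q')\le d(Q,Q'),\qquad w(\widehat Q)\ge w(Q),\qquad w(\widehat Q,\widehat Q')\ge w(Q,Q').
$$
\end{lem}
\begin{proof}
Given $H$ on $\CP^n$, normalize it so that the range of each $H_t$ contains $0$. Pull it back to $\C^{n+1}\setminus0$ and multiply by a radial cut-off function equal to $1$ near $\Sigma$. This does not increase the norm. The new flow preserves $\Sigma$ and covers the flow of $H$, which proves the first two inequalities.

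Let $\iota:\bB^{2n}_R\to\CP^n$ be relative to $Q$. Comparing volumes gives $R\le1$. Since the ball is contractible, $\iota$ has a lift $\sigma$ to $\Sigma$ with $\sigma^*\alpha=\lambda_0$. Consider the domain
$$
\Omega=\{(v,\theta,s)\in\C^n\times\R/\Z\times(0,\infty):\pi\abs v^2\le sR\}.
$$
The map $(v,\theta,s)\mapsto\sqrt s\,e^{2\pi i\theta}\sigma(v/\sqrt s)$ embeds $\Omega$ in $\C^{n+1}$ and pulls $\lambda_0$ back to $\lambda_0(v)+s\,d\theta$. The preimage of $\widehat Q$ is $\{s=1,\ v\in\R^n\}$. If $\iota$ misses $Q'$, then the image of $\Omega$ misses $\widehat Q'$.

Fix $R'<R$ and a small $\e>0$. There is an area-preserving embedding $\zeta\mapsto(\theta(\zeta),s(\zeta))$ of $\bB^2_{R'}$ into $(-\frac12,\frac12)\times\R$ such that
$$
\abs{s(\zeta)-1}\le\tfrac12\pi\abs\zeta^2+\e,
$$
and such that $s=1$ exactly on the real diameter. To construct it, use \cite[Lemma 3.1.5]{Sc05} to send the concentric circles to a nested family of rounded rectangles, symmetric about the line $s=1$, with a real half-axis going into that line. These requirements determine the map, so it intertwines complex conjugation with reflection in the line.

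Suppose $\e<\frac12$ and $\e R\le R-R'$. For $(v,\zeta)\in\bB^{2n+2}_{R'}$ we then have $s(\zeta)>0$ and
$$
s(\zeta)R\ \ge\ R-\e R-\tfrac R2\pi\abs\zeta^2\ \ge\ R'-\pi\abs\zeta^2\ \ge\ \pi\abs v^2.
$$
So $(v,\zeta)\mapsto(v,\theta(\zeta),s(\zeta))$ embeds $\bB^{2n+2}_{R'}$ in $\Omega$, relative to $\widehat Q$. This proves the last two inequalities.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:BC} for $\CP^n$]
Let $g$ be a metric of non-positive curvature on $Q$. Since $Q$ is Lagrangian, $\alpha$ is a flat connection on the principal circle bundle $\widehat Q\to Q$. So $\widehat Q$ is orientable, and the metric $\mathrm{pr}^*g+\alpha^2$ is locally a product and has non-positive curvature. By the Liouville case, $\widehat Q\subset\C^{n+1}$ satisfies \eqref{e:I} and \eqref{e:II}. Lemma~\ref{l:lift} transfers both inequalities to $Q$.
\end{proof}

\section{Infinite width and relative packings}

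\begin{proof}[Proof of Corollary~\ref{c:infinite}]
For (i), let $K$ be a ball of arbitrarily large capacity relative to $\Lambda$. Then $2e(K,\Lambda)\le2E(\Lambda)<w(Q)$, so Lemma~\ref{l:many} gives $w(Q\times\Lambda)=\infty$. The second assertion follows because $w(Q)>0$ and $E(\lambda\Lambda)=\lambda^2E(\Lambda)$, where $E(\Lambda)$ is finite by Lemma~\ref{l:escape}(ii).

For (ii), the Lagrangian $\Lambda$ has infinite width by \cite{Di15}. Its group of disk areas is cyclic because $H_1(\Lambda)=\Z$, and it is non-zero by Gromov's theorem \cite{Gr85}. The claim for $b>E(\Lambda)$ follows from (i) and Lemma~\ref{l:circle}, and $w(\Lambda\times C_\rho)\ge2\rho$ follows from \eqref{e:product}.

The upper bound is the standard argument for disks of least area. Let $a\in\pi_2(\C^4,\Lambda\times C_\rho)$ be the class of $\{\mathrm{pt}\}\times\bB^2_\rho$. It has Maslov index $2$, and its area $\rho$ is the least positive area of any class. Let $J$ be a compatible almost complex structure that is standard outside a compact set. By minimality of the area, $J$-holomorphic disks in the class $a$ cannot bubble, and they are simple by \cite{La11}. For the standard structure they are exactly the disks $\{\mathrm{pt}\}\times\bB^2_\rho$. These are regular, and one of them passes through each point of $\Lambda\times C_\rho$. So for generic $J$ the boundary evaluation map has degree one modulo $2$. By compactness, for every $J$ each point lies on the boundary of a disk in the class $a$.

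Now take $J$ to be standard on a relative ball of capacity $R$, and take a disk through the center. Reflection in the real subspace and the monotonicity inequality give $R\le2\rho$, as in \cite[Corollary 3.10]{BC07}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:packing}]
If $b>E(Q)$, then every ball $K$ relative to $Q$ satisfies $2e(K,Q)<2b\le w(C_b)$. So the first assertion follows from Lemma~\ref{l:many}.

For the second, assume $a_1=\min_ia_i$ and let $R<2a_1$. Put $Q_2=C_{a_1}$ and $Q_1=C_{a_2}\times\dots\times C_{a_n}$, so that $w(Q_1)\ge2a_1$. Lemma~\ref{l:circle} provides a disk $K$ of capacity $R$, relative to $Q_2$, with $e(K,Q_2)<a_1$. Lemma~\ref{l:many} then gives $w_k(T)\ge R$. Letting $R$ tend to $2a_1$ and using Corollary~\ref{c:BC}, we obtain
$$
2a_1\le w_k(T)\le w(T)\le2\,e(T)\le2a_1.\qedhere
$$
\end{proof}

\end{document}
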